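\documentclass[letterpaper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Var}{\mathbf{Var}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\ceil}[1]{\left\lceil #1 \right\rceil}
\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title{A Near-Linear Time Algorithm for High-Accuracy DNF Counting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent
The 1989 algorithm of Karp, Luby and Madras approximates the number of
satisfying assignments of a DNF formula to within $1\pm\eps$ by
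spending $\Theta(\eps^{-2})$ operations per term. This is optimal for
algorithms which treat terms as black boxes, and no algorithm was known
to do better on general formulas. We show that this cost per term is
unnecessary. For a formula with $m$ terms and total size $S$, we count
in time $\tO(S+\eps^{-O(\log\log(1/\eps))})$. This is nearly linear for
all $\eps\ge m^{-c/\log\log m}$, where $c>0$ is a constant, whereas
earlier bounds are nearly linear only for $\eps\ge1/\polylog(S)$. For
every fixed $\gamma>0$, another choice of parameters gives a fully
polynomial scheme with running time
$\tO(S+m\eps^{-\gamma}+m^{1-\Omega(1)}\eps^{-2})$. The algorithm carries
over to DNF formulas the range-efficient sub-sampling with which Nelson
and Woodruff removed the same factor from $L_1$-difference sketching. It
combines this with a new hashing procedure which sparsifies a formula
without comparing its terms to sample points.
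\end{abstract}

\section{Introduction}\label{sec:intro}

Counting the satisfying assignments of a formula in disjunctive normal
form is the standard example of a \#P-complete problem with a fully
polynomial randomized approximation scheme. The input is a formula
$F=T_1\vee\dots\vee T_m$ on $n$ variables, where each \emph{term} $T_j$
is a conjunction of literals, together with an accuracy $\eps$. Writing
$\mu$ for the fraction of assignments which satisfy $F$, we must output
a number in $(1\pm\eps)\mu$ with probability at least $2/3$. Note that
$\mu$ may be exponentially small. We let $S=m+\sum_j|T_j|$ denote the
size of $F$.

Karp and Luby \cite{KL83} found the first approximation scheme, with
running time $O(m^2n/\eps^2)$. Karp, Luby and Madras \cite{KLM89}
reduced this to $O(mn/\eps^2)$, which becomes $\tO(S/\eps^2)$ when
random assignments are generated lazily. A second family of algorithms,
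based on random linear constraints \cite{CMV16}, was brought to
$\tO(mn/\eps^2)$ time by Meel, Shrotri and Vardi \cite{MSV17}. Streaming
algorithms for the problem \cite{PVBM21,MVC21} also pay $\eps^{-2}$ for
each term. To our knowledge the product $m\cdot\eps^{-2}$ has not been
improved for general formulas. For instance, at $\eps=m^{-0.01}$ no
bound better than $m^{1.02}$ was known, even for terms of logarithmic
width.

There is a good reason for the lack of progress. The algorithm of
\cite{KLM89} estimates the size of any union of sets which support size,
sampling and membership queries, and Bringmann {\it et al.}
\cite{BLNRW25} proved that $\Omega(m/\eps^2)$ such queries are
necessary. They also showed that geometry can help: the volume of a
union of $m$ boxes in $\mathbb{R}^d$ can be approximated in time
$(m+\eps^{-2})\log^{O(d)}m$. A DNF formula is a union of boxes in
dimension $d=n$, where this bound is useless. This leaves the question
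of whether DNF counting is really as expensive as the black-box problem.

We answer this question in the negative. Our algorithm can be made to
run in time
\[
\tO\big(S+\eps^{-O(\log\log(1/\eps))}\big),
\]
so that the accuracy costs only logarithmic factors and an additive
term. For any fixed $\gamma>0$ it can also be made to run in either of
the fully polynomial times
\[
\tO\big(S+m\eps^{-\gamma}+\eps^{-O(\log(1/\gamma))}\big)
\qquad\text{and}\qquad
\tO\big(S+m\eps^{-\gamma}+m^{1-c}\eps^{-2}\big),
\]
where $c=c(\gamma)>0$. Up to logarithmic factors, the last bound is
never worse than that of \cite{KLM89}, and it is better by a factor
$m^{\Omega(1)}$ whenever $\eps\le m^{-\Omega(1)}$. No assumption is made
on the widths of the terms or on $\mu$. We do not obtain
$\tO(S+\poly(1/\eps))$, and Remark~\ref{rem:gap} describes an obstacle
to doing so. Our constants are large, and we treat only the uniform
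distribution on assignments.

Our starting point is the $L_1$-difference algorithm of Nelson and
Woodruff \cite{NW09}, which removed a factor of $\eps^{-2}$ from the
time per coordinate of an earlier sketch. They regard each coordinate as
a large range of items and the distance as a number of distinct items.
They sub-sample the items with a pairwise independent \emph{linear} hash
function, using a constant-factor estimate to find the rate at which
$\Theta(\eps^{-2})$ items survive, and then count the survivors exactly.
Because the hash function is linear, a whole range can be processed by
one arithmetic computation \cite{PT07}. No range is ever compared with
$\eps^{-2}$ separate samples.

We do the same with subcubes in place of ranges. The survivors in a term
are the solutions of a linear system, as in \cite{CMV16,MSV17}, so a
term can list them in time proportional to their number. (Bhore {\it et
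al.} \cite{BBCW26} list survivors in a similar way for convex bodies of
constant dimension.) We first cover the terms by clusters of small
diameter, which makes all the linear systems polylogarithmic in size. A
\emph{small} term, one of volume at most $\eps^2\mu$, then costs hardly
more than the time to read it.

The difficulty lies with the \emph{large} terms. In \cite{NW09} at most
two ranges contain any item and they are nested, so a long range need
only count its survivors. Terms overlap arbitrarily, and $m$ large terms
may list the same $\eps^{-2}$ points again and again. Results on DNF
sparsification \cite{GMR13,LWZ21} suggest that almost all large terms
are redundant. But the obvious way of recognizing a redundant term is to
test it against many sample points, which is the cost we wanted to
avoid.

We instead hash the variables into a logarithmic number of buckets,
identify the variables in each bucket up to random signs, and discard a
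term if its image has been seen before. The number of possible images is
small, so few terms remain. On the other hand, hypercontractivity shows
that a term which is the first to cover a set of measure $p$ remains
with probability about $p^{\gamma}$ when there are
$O(\gamma^{-1}\log(1/p))$ buckets. Hence about $p^{-\gamma}$ repetitions
do the work of $1/p$ sample points. This applies to terms of logarithmic
width, and we reduce to that case by grouping the large terms according
to a short parity sketch.

Several ingredients come from elsewhere. The existence of sparsifiers of
the size we need for narrow formulas is due to Lovett, Wu and Zhang
\cite{LWZ21}, who also apply hypercontractivity to the set first covered
by a term. Our contribution there is to find a sparsifier quickly, and
our argument happens to reprove the case of their theorem that we use.
Hashing the variables is in the spirit of color-coding \cite{AYZ95}. The
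parity sketch is a variant of that of Kushilevitz, Ostrovsky and Rabani
\cite{KOR00}. The clusters are obtained from bit sampling \cite{IM98},
turned into a sparse graph as in \cite{HIS13}.

\section{Preliminaries}\label{sec:prelim}

We write $\log$ for the binary logarithm and $[k]$ for $\{1,\dots,k\}$.
We assume that $m\ge2$, that $\eps\le1/2$, and that variables are named
by integers in $[S]$. The model is a word RAM with words of
$\Theta(\log(S/\eps))$ bits, and $\tO$ hides factors polynomial in
$\log(S/\eps)$. Very small numbers are stored with a separate exponent.

A term is a set of literals containing no complementary pair. We also
use it to denote the subcube of assignments which satisfy it. The
\emph{volume} $\vol(A)$ of a set of assignments is its uniform
probability, so $\vol(T)=2^{-|T|}$, and $|T|$ is the \emph{width} of
$T$. The distance $d(T,T')$ is the number of literals which belong to
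exactly one of $T,T'$. It is a metric. Two terms together contain
$(|T|+|T'|+d(T,T'))/2$ distinct literals, and therefore
\begin{equation}\label{eq:overlap}
\vol(T\wedge T')\le\sqrt{\vol(T)\vol(T')}\cdot2^{-d(T,T')/2}.
\end{equation}

For an ordered list of terms, the \emph{new part} $A_j$ of the $j$th
term is the set of assignments which satisfy it and no earlier term. We
put $p_j=\vol(A_j)$. The sets $A_j$ partition the union of the list.

Let $w_{\min}$ be the least width in $F$. The terms of width more than
$w_{\min}+\log(4m/\eps)$ have total volume at most $\eps\mu/4$. We
delete them at the outset, and from now on $F$ and $\mu$ refer to what
remains. It then suffices to estimate $\mu$ within $1\pm3\eps/4$. We
keep the original values of $m$ and $S$ as upper bounds. After this step
any two widths differ by at most $\log(4m/\eps)$, and every term
satisfies
\begin{equation}\label{eq:range}
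\frac{\eps\mu}{4m^2}\le\vol(T)\le\mu .
\end{equation}

\section{Main Counting Algorithm}\label{sec:body}

\subsection{Handling Small Terms}\label{sec:small}

The subroutine \textsc{SubSample} of Figure~\ref{fig:sub} receives an
ordered list of some of the terms of $F$ and a set $J$ of positions in
the list, and estimates $\sum_{j\in J}p_j$. It is also given a power of
two $N$, and it puts $Nv$ sample points on average in a set of volume
$v$. We fix
\[
\beta=\eps^2/16,\qquad L=\ceil{2\log(m^2/\beta)}.
\]
By \eqref{eq:overlap}, two terms at distance more than $L$ overlap in
volume at most $\beta\mu/m^2$. Such overlaps can be ignored, so we may
work inside clusters of nearby terms. We build the clusters with the
following result.

\begin{theorem}[Awerbuch {\it et al.} \cite{ABCP98}]\label{thm:abcp}
Given an unweighted graph with $m$ vertices and $m'$ edges, one can
compute in time $(m+m')\polylog(m)$ a family of vertex sets such that
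every ball of radius $2$ is contained in some set, any two vertices of a
set are at distance $O(\log m)$, and every vertex is in $O(\log m)$
sets.
\end{theorem}

\begin{lemma}\label{lem:cover}
Given some of the terms of $F$, in time $\tO(S)$ and with probability at
least $0.99$ we can find a family of sets of these terms, called
clusters, and a \emph{home} cluster for each term, with the following
properties. Each term is in $O(\log m)$ clusters. Each cluster has
diameter $D=O(L\log^2m)$. The home of $T$ contains all given terms
within distance $L$ of $T$.
\end{lemma}
\begin{proof}
We build a graph on the terms in $Q=\ceil{2\log m}+10$ rounds. In a
round, mark each literal independently with probability $1/(2L)$, and
sort the terms by their sets of marked literals. Connect each class of
terms with equal marked sets by a star.

Terms at distance $d$ fall in the same class with probability
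$(1-1/(2L))^d$. This is at least $1/2$ if $d\le L$, and it is always at
most $e^{-d/(2L)}$. By a union bound, with probability at least $0.99$
every pair at distance at most $L$ shares a class in some round, and no
pair at distance more than $2L\ln(1000Qm^2)$ ever does. In that case
close pairs are within two edges of each other, and every edge joins
terms at distance $O(L\log m)$. Theorem~\ref{thm:abcp} now gives the
clusters.

To find the homes, flag in each cluster the vertices with a neighbor
outside it, and then the neighbors of those vertices. The cluster can
serve as the home of any unflagged member. Each edge is examined
$O(\log m)$ times.
\end{proof}

\begin{figure}[t]
\begin{center}
\fbox{\parbox{6.2in}{
\underline{Subroutine \textsc{SubSample}$((T_j)_j,J,N)$}:
\begin{enumerate}
\item Compute the clusters of Lemma~\ref{lem:cover} and set $Z=0$.
Perform Steps 2--4 for each cluster, with independent randomness.
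\item Choose any term $T_*$ of the cluster. Call its variables
\emph{outer} and all other variables \emph{inner}. Let $V$ be the set of
outer variables, and let $a\in\F_2^V$ satisfy $T_*$. Put
$u=\max(0,\log N-|V|)$ and $t=\max(0,|V|-\log N)$. An \emph{index} is a
pair $(y,z)\in\F_2^V\times\F_2^u$.
\item Take independent, uniformly random affine forms on the indices:
$g_1,\dots,g_t$, and $f_i$ for each inner variable $i$. An index
\emph{survives} if $g_1,\dots,g_t$ vanish on it. Its \emph{point} is the
assignment which is $a+y$ on $V$ and $f_i(y,z)$ at each inner variable
$i$.
\item For each term $T_j$ of the cluster, in list order, enumerate the
surviving indices whose points satisfy $T_j$. If $j\in J$ and this
cluster is the home of $T_j$, add to $Z$ the number of these indices not
enumerated for an earlier term of the cluster.
\item Output $Z/N$.
\end{enumerate}
}}
\end{center}
\caption{The \textsc{SubSample} subroutine}\label{fig:sub}
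\end{figure}

\begin{theorem}\label{thm:sub}
Suppose that $|\log(N\mu)|=O(\log(1/\eps))$, and condition on any
successful outcome of Step 1. Let $\nu=\sum_{j\in J}p_j$. The output $Y$
of \textsc{SubSample} satisfies
\[
\nu\le\E[Y]\le\nu+\beta\mu,\qquad \Var[Y]\le\E[Y]/N .
\]
The expected running time is $\tO(S+N\sum_j\vol(T_j))$, where the sum is
over the whole list.
\end{theorem}
\begin{proof}
Fix a cluster and a set $W$ of assignments. Let $Z_W$ be the number of
surviving indices whose points lie in $W$. An index survives with
probability $2^{-t}$, and the inner part of its point is uniform and
independent of this event. Summing over all indices gives
\[
\E[Z_W]=2^{u-t+|V|}\vol(W)=N\vol(W).
\]
A random affine form takes independent values at any two distinct
indices. Thus $Z_W$ is a sum of pairwise independent indicators, and
$\Var[Z_W]\le\E[Z_W]$.

Let $W_j$ be the set of assignments which satisfy $T_j$ and no earlier
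term of its home. Then $W_j\supseteq A_j$. Every term outside that home
is at distance more than $L$ from $T_j$, so
$\vol(W_j)\le p_j+\beta\mu/m$. The sets $W_j$ of terms with the same
home are disjoint. A cluster adds to $Z$ exactly $Z_W$, where $W$ is the
union of the $W_j$ over those $j\in J$ whose home it is. Hence
$\E[Z]=N\sum_{j\in J}\vol(W_j)$. The clusters are independent, so
$\Var[Z]\le\E[Z]$. This proves both claims about $Y$.

We turn to the running time. For a term $T$ of a cluster, we find the at
most $D$ literals in which it differs from $T_*$. This takes time
$\tO(|T|+1)$, since the two widths differ by $\tO(1)$. For the point of
$(y,z)$ to satisfy $T$, the coordinate $y_i$ must be $0$ where $T$
agrees with $T_*$ and $1$ where it has the opposite literal. It is free
where $T$ omits variable $i$. So at most $D$ coordinates of $y$ can be
nonzero. The remaining conditions are $t$ affine equations for survival
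and one for each of the at most $D$ inner literals of $T$.

By \eqref{eq:range}, $u+t=|\log(N\vol(T_*))|=O(\log(m/\eps))$. We thus
have a linear system with $\tO(1)$ equations and unknowns. The
coefficients of the forms are drawn when first needed and kept in a
dictionary. Gaussian elimination takes time $\tO(1)$. After it, each
solution is produced, with $y$ written as a sparse vector, and looked up
in a dictionary of earlier solutions in time $\tO(1)$. The expected
number of solutions is $N\vol(T)$, and each term lies in $O(\log m)$
clusters.
\end{proof}

\subsection{Handling Large Terms}\label{sec:large}

We first consider a list of terms of width at most $w$, where $w\ge1$.
For $k\ge w$, a \emph{$k$-fold} of the list is the following experiment.
Choose $h(i)\in[k]$ and $b_i\in\{0,1\}$ uniformly and independently for
every variable $x_i$, and substitute
\[
x_i=\xi_{h(i)}\oplus b_i ,
\]
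where $\xi_1,\dots,\xi_k$ are new variables. Each term becomes either a
contradiction or a term of width at most $w$ in the new variables, which
we call its \emph{image}. The fold \emph{keeps} a term if it has an
image and no earlier term has the same image. The number of terms kept
is at most
\begin{equation}\label{eq:images}
\sum_{i\le w}\binom{2k}{i}\le(2ek/w)^w .
\end{equation}
Our analysis of folding uses a standard consequence of
hypercontractivity.

\begin{theorem}[Small-set expansion; see {\cite[Chapter 9]{OD14}}]
\label{thm:sse}
Let $A\subseteq\{0,1\}^n$ have volume $p$, and let $\widehat{1_A}$ be
the Fourier transform of its indicator. For $0\le\rho\le1$,
$\sum_{I\subseteq[n]}\rho^{|I|}\,\widehat{1_A}(I)^2\le p^{2/(1+\rho)}$.
\end{theorem}

\begin{lemma}\label{lem:keep}
If $p_j\ge e^{-\ell}$, then a $k$-fold keeps the $j$th term with
probability at least $\frac12e^{-2\ell^2/k}$.
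\end{lemma}
\begin{proof}
For $\xi\in\{0,1\}^k$ let $x(\xi)$ be the assignment given by the
substitution. Let $X$ be the fraction of $\xi$ with $x(\xi)\in A_j$. Any
such $\xi$ satisfies the image of the $j$th term and no earlier image.
So the term is kept whenever $X>0$. Each $x(\xi)$ is uniform, and hence
$\E[X]=p_j$.

Fix $\xi,\xi'$ and put $\rho=\frac1k\sum_{l}(-1)^{\xi_l+\xi'_l}$. The
pairs $(x_i(\xi),x_i(\xi'))$ are independent for different $i$, and each
consists of two uniform bits with correlation $\rho$. By
Theorem~\ref{thm:sse} applied with $|\rho|$,
\[
\Pr[x(\xi),x(\xi')\in A_j]=\sum_I\rho^{|I|}\,\widehat{1_{A_j}}(I)^2
\le p_j^{2/(1+|\rho|)}\le p_j^{2-2|\rho|}\le p_j^2\,e^{2\ell|\rho|}.
\]
For uniform $\xi,\xi'$, the number $\rho$ is an average of $k$
independent signs, so
$\E[e^{2\ell|\rho|}]\le2\cosh(2\ell/k)^k\le2e^{2\ell^2/k}$. Therefore
$\E[X^2]\le2p_j^2e^{2\ell^2/k}$, and the lemma follows from
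$\Pr[X>0]\ge\E[X]^2/\E[X^2]$.
\end{proof}

Comparing Lemma~\ref{lem:keep} with \eqref{eq:images} shows that terms
with tiny new parts are negligible even in total. The statement below is
a form of the compression theorem of \cite{LWZ21}.

\begin{lemma}\label{lem:tail}
For every integer $\ell\ge30w$, the sum of all $p_j$ with
$p_j<e^{-\ell}$ is at most $9e^{-\ell/2}$.
\end{lemma}
\begin{proof}
For an integer $i\ge\ell$, let $m_i$ be the number of $j$ with
$e^{-(i+1)}\le p_j<e^{-i}$. A fold with $k=8(i+1)$ keeps each of these
terms with probability at least $\frac12e^{-(i+1)/4}$. By
\eqref{eq:images},
\[
m_i\le2e^{(i+1)/4}\big(16e(i+1)/w\big)^w\le2e^{(i+1)/2},
\]
where we used that $\ln(16ev)\le v/4$ for $v\ge30$. The sum in question
is thus at most
$\sum_{i\ge\ell}m_ie^{-i}\le2\sqrt e\sum_{i\ge\ell}e^{-i/2}\le9e^{-\ell/2}$.
\end{proof}

Now let $r\ge1$ be an integer, and let $H$ be a set of terms of $F$,
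each of volume at least $2^{-r}\mu$. When $\mu$ is tiny these terms are
wide, and they cannot be folded directly. We split them into $2^{O(r)}$
groups, each of which is a common conjunction times a narrow formula.

Assign to every literal an independent, uniformly random unit vector of
$\F_2^{80r}$. The \emph{syndrome} $\sigma(T)$ is the sum of the vectors
of the literals of $T$. A \emph{bucket} is a class of terms of $H$ with
equal syndromes. In each bucket choose a term $T_*$. Split every term
$T$ of the bucket into its \emph{outer part}, consisting of its literals
on the variables of $T_*$, and its \emph{inner part}, consisting of the
rest. A \emph{group} is a class of terms in one bucket with equal outer
parts.

\begin{lemma}\label{lem:groups}
With probability at least $0.99$, every inner part has width at most
$88r$ and there are at most $2^{258r}$ groups.
\end{lemma}
\begin{proof}
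Assume that $H$ is nonempty. Let $P_1,\dots,P_q$ be a maximal set of
terms of $H$ with pairwise distances greater than $4r$. Consider the
function $f=\sum_i1_{P_i}/\sqrt{\vol(P_i)}$ of a uniform assignment. We
have $\E[f]\ge q\sqrt{2^{-r}\mu}$, and \eqref{eq:overlap} gives
$\E[f^2]\le q+q^22^{-2r}$. The support of $f$ has volume at most $\mu$,
so $\E[f]^2\le\mu\E[f^2]$. Thus $2^{-r}q^2\le q+2^{-2r}q^2$, which gives
$q\le2^{r+1}$.

Put $s=80r$, and suppose that $d=d(P_i,P_{i'})\ge s$. Then
$\sigma(P_i)+\sigma(P_{i'})$ is a sum of $d$ independent random unit
vectors. By Fourier inversion, it takes any given value with probability
at most
\[
2^{-s}\sum_{l=0}^s\binom sl\Big|1-\frac{2l}s\Big|^d
\le2^{1-s}\sum_{l\le s/2}\binom sle^{-2l}
\le2\Big(\frac{1+e^{-2}}2\Big)^s\le2^{1-0.81s}.
\]
There are at most $2^{0.47s}$ vectors of Hamming weight at most
$8r=s/10$. So the sum has weight at most $8r$ with probability at most
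$2^{1-27r}$. There are at most $2^{2r+1}$ pairs $i,i'$, and hence with
probability at least $0.99$ this happens for no pair at distance $s$ or
more. Assume this from now on.

Let $T,T'$ share a bucket. By maximality they are within distance $4r$
of some $P_i$ and $P_{i'}$, respectively. The Hamming distance between
two syndromes is at most the distance between the terms. So
$\sigma(P_i)+\sigma(P_{i'})$ has weight at most $8r$, and therefore
$d(P_i,P_{i'})<80r$. It follows that $d(T,T')\le88r$. Taking $T'=T_*$
bounds the width of the inner part of $T$.

It remains to count the groups in a bucket. Let $B$ be the set of
assignments to the variables of $T_*$ which satisfy the outer part of
some term of the bucket. For each of them, at least a $2^{-88r}$
fraction of its extensions satisfy $F$. Hence
$\mu\ge|B|\vol(T_*)2^{-88r}$, so $|B|\le2^{89r}$. An outer part is
determined by two elements of $B$, namely those obtained by setting all
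the variables it omits to $0$, and all of them to $1$. Each of the at
most $2^{80r}$ buckets therefore has at most $2^{178r}$ groups.
\end{proof}

\begin{figure}[t]
\begin{center}
\fbox{\parbox{6.2in}{
\underline{Subroutine \textsc{Thin}$(H,r,\gamma)$}:
\begin{enumerate}
\item Set $w=88r$, $\ell=30w$, $k=\ceil{3\ell^2/(\gamma r)}$ and
$R=\ceil{\ell\,2^{\gamma r}}$.
\item Compute the syndromes and split $H$ into groups. Fix an order on
each group.
\item For each group, perform $R$ independent $k$-folds of its list of
inner parts.
\item Output the set $H'$ of terms whose inner part was kept at least
once.
\end{enumerate}
}}
\end{center}
\caption{The \textsc{Thin} subroutine}\label{fig:thin}
\end{figure}

The subroutine \textsc{Thin} of Figure~\ref{fig:thin} folds each group
separately.

\begin{theorem}\label{thm:thin}
Let $1\le r\le2\log(1/\eps)$ and $1/(2r)\le\gamma\le1/2$, and let every
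term of $H$ have volume at least $2^{-r}\mu$. With probability at least
$0.98$, \textsc{Thin} runs in time $\tO(S+m2^{\gamma r})$ and outputs a
set $H'\subseteq H$ of $2^{O(r\log(1/\gamma))}$ terms such that the
assignments covered by $H$ but not by $H'$ have volume at most
$2^{-r}\mu$.
\end{theorem}
\begin{proof}
Condition on syndromes for which Lemma~\ref{lem:groups} holds. Step 2
takes time $\tO(S)$ by sorting. A fold needs $O(w)$ dictionary
operations per term to find the images, followed by one sort, and so it
takes time $\tO(1)$ per term. This gives the time bound. Since
$k/w=O(1/\gamma)$, \eqref{eq:images} gives
\[
|H'|\le2^{258r}R\,(2ek/w)^w=2^{O(r\log(1/\gamma))}.
\]

Consider one group, and define the numbers $p_j$ for its list of inner
parts. We have $2\ell^2/k\le\frac23\gamma r\le\gamma r\ln2$. By
Lemma~\ref{lem:keep}, an inner part with $p_j\ge e^{-\ell}$ is kept by
each fold with probability at least $2^{-\gamma r-1}$. It is therefore
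missed by all $R$ folds with probability at most $e^{-\ell/2}$. The
volume which the list loses is at most the sum of $p_j$ over the missed
inner parts. By Lemma~\ref{lem:tail} and $\sum_jp_j\le1$, its
expectation is at most $10e^{-\ell/2}$.

The volume which the group loses is this amount times the volume of the
common outer part. For any term $T$ of the group, the latter is at most
$2^w\vol(T)\le2^{88r}\mu$. Summing over the groups, the expected loss is
at most
\[
2^{258r}\cdot2^{88r}\mu\cdot10e^{-1320r}\le2^{-r}\mu/100 .
\]
Markov's inequality completes the proof.
\end{proof}

\subsection{The Full Algorithm}\label{sec:full}

As in \cite{NW09}, we choose the sampling rate by running the earlier
algorithm at constant accuracy.

\begin{theorem}[Karp, Luby and Madras \cite{KLM89}]\label{thm:klm}
Given $m$ finite sets of known sizes, the size of their union can be
approximated within $1\pm1/3$ with probability at least $0.95$ using
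$O(m)$ uniform samples from individual sets, $O(m)$ tests of whether a
sampled element belongs to a given set, and $\tO(m)$ further time.
\end{theorem}

For our terms a sample or a test takes time $\tO(w_{\min}+1)$, provided
the free variables of a sample are drawn only when they are first
examined. Since $m(w_{\min}+1)\le S$, the total time is $\tO(S)$.
Multiplying the estimate by $3/2$ and rounding up gives a power of two
$\tilde\mu\in[\mu,4\mu]$.

The main algorithm, \textsc{DNF-Count}, appears in
Figure~\ref{fig:main}. It estimates the thinned formula at the full
sampling rate, and estimates what thinning lost at a lower rate.

\begin{figure}[t]
\begin{center}
\fbox{\parbox{6.2in}{
\underline{Main Algorithm \textsc{DNF-Count}$(F,\eps,r,\gamma)$}:
\begin{enumerate}
\item Obtain a power of two $\tilde\mu\in[\mu,4\mu]$ from
Theorem~\ref{thm:klm}. Let $K$ be the least power of two with
$K\ge2^{10}/\eps^2$.
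\item Let $H$ be the set of terms of volume at least $2^{-r}\tilde\mu$,
and let $H'=\textsc{Thin}(H,r,\gamma)$. Let $F'$ consist of $H'$ and all
terms outside $H$.
\item Let $Y_1$ be the output of \textsc{SubSample} on the list $F'$,
with $J$ the set of all positions and $N=K/\tilde\mu$.
\item Let $Y_2$ be the output of \textsc{SubSample} on the list $F'$
followed by $H\setminus H'$, with $J$ the positions of $H\setminus H'$
and $N=2^{-r}K/\tilde\mu$.
\item Output $Y_1+Y_2$.
\end{enumerate}
}}
\end{center}
\caption{The \textsc{DNF-Count} algorithm}\label{fig:main}
\end{figure}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds for
every integer $r$ with $1\le r\le2\log(1/\eps)$ and every
$\gamma\in(0,1/2]$. With probability at least $2/3$, \textsc{DNF-Count}
outputs a number in $(1\pm3\eps/4)\mu$ within time
\[
\tO\Big(S+m2^{\gamma r}+\eps^{-2}\big(m2^{-r}+2^{Cr\log(1/\gamma)}\big)\Big).
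\]
\end{theorem}
\begin{proof}
If $\gamma<1/(2r)$ we run the algorithm with $\gamma=1/(2r)$, which
increases the stated bound by at most a constant factor.

Condition on the success of Step 1, of \textsc{Thin}, and of the two
cluster computations, and fix their outcomes. These fail with total
probability at most $0.05+0.02+0.02$. Theorem~\ref{thm:thin} applies
because $\tilde\mu\ge\mu$. Theorem~\ref{thm:sub} applies because in both
calls $2^{-r}K/4\le N\mu\le K$.

Let $\mu'$ be the volume covered by $F'$, so that
$0\le\mu-\mu'\le2^{-r}\mu$. The quantity $\nu$ of Theorem~\ref{thm:sub}
is $\mu'$ in Step 3 and $\mu-\mu'$ in Step 4. Hence
\[
\mu\le\E[Y_1+Y_2]\le\mu+2\beta\mu\le(1+\eps/16)\mu .
\]
Since $\beta\le2^{-r}$ and $\tilde\mu\le4\mu$, we also have
\[
\Var[Y_1]\le\frac{2\mu\tilde\mu}{K}\le\frac{8\mu^2}K,\qquad
\Var[Y_2]\le\frac{2^{1-r}\mu\cdot2^r\tilde\mu}{K}\le\frac{8\mu^2}K .
\]
The two estimates are independent under our conditioning. By Chebyshev's
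inequality, $Y_1+Y_2$ is farther than $\eps\mu/2$ from its mean with
probability at most $64/(K\eps^2)\le1/16$.

Steps 1 and 2 take time $\tO(S+m2^{\gamma r})$. In Step 3, the terms
outside $H$ have volume less than $2^{-r}\tilde\mu$ and those of $H'$
have volume at most $\tilde\mu$. Its expected time is therefore
$\tO(S+K(m2^{-r}+|H'|))$. In Step 4 every term has volume at most
$\tilde\mu$, so the expected time is $\tO(S+Km2^{-r})$. By Markov's
inequality, these steps exceed $20$ times their expected time with
probability at most $0.05$. All the failure probabilities add up to less
than $1/3$.
\end{proof}

Stopping the algorithm when its time is used up makes the bound hold in
the worst case. The deletion in Section~\ref{sec:prelim} changed the
answer by at most an $\eps/4$ fraction. It remains to choose $r$ and
$\gamma$.

\begin{theorem}\label{thm:final}
Let $F$ be a DNF formula with $m$ terms and size $S$, and let
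$\eps\in(0,1/2]$. The number of satisfying assignments of $F$ can be
approximated within $1\pm\eps$, with probability at least $2/3$, in each
of the following times:
\begin{enumerate}
\item[(a)] $\tO\big(S+\eps^{-O(\log\log(4/\eps))}\big)$;
\item[(b)] $\tO\big(S+m\eps^{-\gamma}+\eps^{-O(\log(1/\gamma))}\big)$,
for any fixed $\gamma\in(0,1/2]$;
\item[(c)] $\tO\big(S+m\eps^{-\gamma}+m^{1-c}\eps^{-2}\big)$, for any
fixed $\gamma\in(0,1/2]$ and some $c=\Omega(1/\log(1/\gamma))$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $r_0=\floor{2\log(1/\eps)}$, so that $r_0\ge2$ and
$\eps^{-2}2^{-r_0}\le2$. For (a), apply Theorem~\ref{thm:main} with
parameters $r_0$ and $1/r_0$. For (b), apply it with parameters $r_0$
and $\gamma/2$.

For (c), put $c=1/(1+C\log(2/\gamma))$ and use the parameters
$r=\min(r_0,\ceil{c\log m})$ and $\gamma/2$. Then
$2^{\gamma r/2}\le\eps^{-\gamma}$ and
$2^{Cr\log(2/\gamma)}=O(m^{1-c})$. Also
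$\eps^{-2}m2^{-r}\le2m+m^{1-c}\eps^{-2}$.
\end{proof}

\begin{remark}\label{rem:gap}
One would like to combine (a) and (b) into the bound
$\tO(S+\poly(1/\eps))$. This would solve the following problem in time
$m\cdot\poly(w,\log m)+2^{O(w)}$: given a family $\mathcal A$ of $m$
sets and sets $B_1,\dots,B_{2^w}$, all of size at most $w$, decide
whether some $A\in\mathcal A$ is disjoint from some $B_j$.

To see this, take a variable $x_e$ for each element $e$, and $w$ more
variables encoding a number $z\in[2^w]$. The terms $(z=j)\wedge x_e$,
for all $j$ and $e\in B_j$, cover volume exactly
$1-2^{-w}\sum_j2^{-|B_j|}$. Now add the term $\bigwedge_{e\in A}x_e$ for
each $A\in\mathcal A$. The volume is unchanged if there is no disjoint
pair, and it grows by at least $2^{-3w}$ otherwise. So accuracy
$\eps=2^{-3w}/3$ decides the problem. We know of no algorithm for it
that is this fast. The separating collections of Fomin {\it et al.}
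\cite{FLPS16} give a trade-off of the same shape as (b).
\end{remark}

\end{document}
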